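\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,cite}
\usepackage[margin=0.95in]{geometry}
\def\calA{\mathcal{A}}
\def\Ex{\mathbb{E}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title{An Optimal Randomized Algorithm for Many Faces\\ in Arrangements of Segments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-0.5in}

\begin{abstract}
Given $n$ segments and $m$ points in the plane, we study the problem of constructing the faces of the arrangement of the segments that contain the points.

We give a Las Vegas algorithm of $O(m^{2/3}n^{2/3}+(m+n)\log n)$ expected time. This matches the lower bound known for lines. The best previous algorithm for segments [Wang, 2022] is slower by a factor of $\log n$ when $m=\Theta(n)$. More generally, our expected time is $O(m^{2/3}K^{1/3}+(m+n)\log n)$, where $K$ is the number of crossings. In particular, a single face can be constructed in $O(n\log n)$ expected time, which improves the $O(n\alpha(n)\log n)$ bound of [Chazelle, Edelsbrunner, Guibas, Sharir, and Snoeyink, 1993]; here $\alpha$ is the inverse Ackermann function.

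We also prove that any $m$ faces have $O(m^{2/3}n^{2/3}+n\alpha(n))$ edges. This bound is tight, and it removes the term $n\log m$ from the bound of [Aronov, Edelsbrunner, Guibas, and Sharir, 1992].
\end{abstract}

\section{Introduction}

Let $S$ be a set of $n$ segments and $P$ a set of $m$ points in the plane. The many-faces problem asks for every face of the arrangement of $S$ in which some point of $P$ lies. Each such face is to be reported once, by listing its boundary cycles. We write $K$ for the number of crossing pairs of segments.

\paragraph{The line case.}
Suppose first that $S$ consists of lines. After the work of Edelsbrunner, Guibas, and Sharir~\cite{EGS}, Agarwal~\cite{Ag}, and Agarwal, Matou\v{s}ek, and Schwarzkopf~\cite{AMS}, Wang~\cite{W22} solved this case in $O(m^{2/3}n^{2/3}\log^{2/3}(n/\sqrt m)+(m+n)\log n)$ time. He recently reduced the time to $O(m^{2/3}n^{2/3}+(m+n)\log n)$ and proved a matching lower bound for algebraic decision trees~\cite{W26}. That paper asks whether its techniques can help with segments, whose faces need not be convex or simply connected.

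\paragraph{The segment case.}
For segments, Agarwal~\cite{Ag} obtained $O(m^{2/3}n^{2/3}\log n\log^{2.11}(n/\sqrt m)+n\log^3n+m\log n)$ time. The randomized algorithm of~\cite{AMS} takes $O(m^{2/3}K^{1/3}\log^2(K/m)+(n\alpha(n)+n\log m+m)\log n)$ expected time. Wang~\cite{W22} gave a deterministic algorithm with running time
\[
O\big(m^{2/3}n^{2/3}\log n+\tau(n\alpha^2(n)+n\log m+m)\log n\big),\qquad \tau=\min\{\log m,\log(n/\sqrt m)\},
\]
and a randomized one with expected time $O(m^{2/3}K^{1/3}\log n+\tau(n\alpha(n)+n\log m+m)\log n\log K)$.

We solve the problem in $O(m^{2/3}n^{2/3}+(m+n)\log n)$ expected time (Theorem~\ref{thm:main}). This matches the lower bound of~\cite{W26} for all $m$ and $n$, and it contains the bound for lines as a special case. We then refine the bound to $O(m^{2/3}K^{1/3}+(m+n)\log n)$, without knowing $K$ in advance (Theorem~\ref{thm:K}). Our algorithms always give the correct answer, but they are randomized; we do not improve the deterministic bounds.

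\paragraph{The single face problem.}
The result is new already for $m=1$. The best bounds for one face have been $O(n\alpha(n)\log n)$ expected time~\cite{CEGSS} and $O(n\alpha^2(n)\log n)$ deterministic time~\cite{AGR}, whereas the upper envelope can be found in $O(n\log n)$ time~\cite{He}. We achieve $O(n\log n)$ expected time for an arbitrary face, and even for $O(\sqrt n\log^{3/2}n)$ faces (Theorem~\ref{thm:second}).

\paragraph{The combinatorial bound.}
Aronov, Edelsbrunner, Guibas, and Sharir~\cite{AEGS} proved that $m$ faces have $O(m^{2/3}n^{2/3}+n\alpha(n)+n\log m)$ edges, while the lower bound is $\Omega(m^{2/3}n^{2/3}+n\alpha(n))$~\cite{EGS}. We show that the lower bound is tight (Theorem~\ref{thm:comb}).

\paragraph{Our approach.}
Two combinatorial facts drive the algorithm. The first is that $m$ faces have $O(n+m^2)$ incidences with the segments, as Canham~\cite{Ca} showed for lines. We join consecutive faces along each segment by an arc, as in crossing-number proofs such as~\cite{AAS}, and apply a theorem of Przytycki~\cite{Pr}. (Hubard and Parlier~\cite{HP} have used that theorem to prove crossing lemmas.) The second fact is that the factor $\alpha(n)$ is caused only by segments with few crossings. It therefore disappears from a random sample if the sampling rate is itself chosen at random.

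The algorithm refines the faces of a sample, in the manner of~\cite{CS,AMS}. When $m$ is slightly above $\sqrt n$, we can afford only constant time per output edge. We then obtain most edges from the line algorithm of~\cite{W26}, used as a black box inside the dual cutting scheme of~\cite{W22}.

\paragraph{Outline.}
Section~\ref{sec:pre} collects notation and tools. The combinatorial results are proved in Section~\ref{sec:comb}, and the algorithms are presented in Section~\ref{sec:alg}.

\section{Preliminaries}\label{sec:pre}

We use the real RAM, write $\log x$ for $\log_2\max\{x,2\}$, and assume that $n$ exceeds a suitable constant. For a set $X$ of segments or lines, $\calA(X)$ is its arrangement and $F_p(X)$ is the face containing $p$. A face is \emph{nonempty} if it contains a point of $P$. The \emph{size} of a set of faces is the total length of their boundary cycles. We work inside a large box, and call the face adjacent to the box the \emph{outer face}. A many-faces algorithm finds the outer face if we give it one extra point.

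We assume general position and resolve degeneracies by symbolic perturbation~\cite{EM}. Our algorithms create subsegments of $S$ that may touch or overlap. We \emph{normalize} such a set by uniting the subsegments that meet on a common input segment and then prolonging each resulting segment infinitesimally. This restores general position without changing the faces.

\paragraph{Known results.}
Besides planar point location~\cite{Ki}, we use the following results throughout.
\begin{itemize}
\item[(F1)] A face with $k$ segments on its boundary has size $O(k\alpha(k))$~\cite{GSS}.
\item[(F2)] For segments, the nonempty faces can be computed in $O((m^{2/3}n^{2/3}+m+n)\log^4n)$ time~\cite{Ag,W22}.
\item[(F3)] For lines, they can be computed in $O(m^{2/3}n^{2/3}+(m+n)\log n)$ time~\cite{W26}.
\item[(F4)] A polygonal domain with $N$ vertices and $h$ holes can be preprocessed in $O((N+h^2)\log^{O(1)}N)$ time for ray-shooting queries of $O(\log N)$ time each~\cite{CW}.
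\item[(F5)] The trapezoidal diagram of $N$ segments that form $k$ polygonal chains and have $A$ intersecting pairs can be built in $O(A+N\log^*N+k\log N)$ expected time~\cite{CCT}.
\end{itemize}

A segment is \emph{incident} to an open set if a piece of it of positive length lies on the boundary of the set. A \emph{family} is a set of segments with disjoint relative interiors. The incidence graph between a family and a collection of disjoint connected open sets avoiding it is planar. This gives the first statement below, and together with (F1) the second.
\begin{itemize}
\item[(F6)] A family of $k$ segments has $O(k+q)$ incidences with $q$ such sets. In the arrangement of $t$ families with $N$ segments in all, any $m$ faces have size $O((N+tm)\alpha(N))$.
\end{itemize}

\paragraph{Cuttings.}
For $n$ lines and $1\le r\le n$, a \emph{$(1/r)$-cutting} divides the plane into $O(r^2)$ triangles, each crossed by $O(n/r)$ lines. Chazelle's algorithm~\cite{Ch} constructs one in $O(nr)$ time, as the last level of a hierarchy of depth $O(\log r)$. The root is the whole plane, every cell is divided into $O(1)$ children, and the lists of lines crossing the cells have total size $O(nr)$ over all levels. When a cutting is used to clip segments, we shift it infinitesimally so that no segment runs along a side. This adds $O(1)$ segments to each list.

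\paragraph{Assembling faces.}
Let $X$ be a set of segments, and consider $q$ convex polygons with disjoint interiors, called \emph{cells}. In each cell, $O(1)$ sides are \emph{portals} and the others are \emph{solid}. Removing $X$ and the solid sides from the union of the cells leaves connected \emph{regions}. For a cell $\Delta$ with $|\Delta|$ sides, let $X_\Delta$ consist of the $n_\Delta$ segments that meet its interior, clipped to $\Delta$. To \emph{solve} $\Delta$ is to compute the outer face of $\calA(X_\Delta)$ and the faces containing points of $P\cap\Delta$. We assume that $|X|$ and $|\Delta|$ are polynomial in $n$, and we use the inequality
\begin{equation}\label{eq:young}
x\log y=O(y+x\log x).
\end{equation}

\begin{lemma}\label{lem:glue}
After all cells are solved, the regions containing points of $P$ can be reported in expected time
$O(q\log q+m\log n+\sum_\Delta(|\Delta|+n_\Delta\log n_\Delta))$ plus the total size of the solutions.
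\end{lemma}
\begin{proof}
The bounded faces of $\calA(X_\Delta)$ are already regions. The remaining parts of $\Delta$ are the components of its intersection with the outer face. To find them, sort the endpoints on $\partial\Delta$ and splice $\partial\Delta$ into the cycles of the outer face. The cycles that miss $\partial\Delta$, and the points of $P$, are assigned to components by shooting upward. For this we use the trapezoidal diagram of the outer face and, if no edge is hit, binary search on $\partial\Delta$. The outer face has at most $n_\Delta$ cycles and $O(n_\Delta\alpha(n_\Delta))$ edges, so (F5) and (\ref{eq:young}) bound the cost.

A plane sweep finds the $O(q)$ pairs of overlapping portals. Merging the sorted lists along them tells us which components are adjacent. A graph search from the components containing points of $P$ then yields the regions.
\end{proof}

\paragraph{Random sampling.}
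Fix a subset $X_0\subseteq X$. For $g\ge2$, let $R(g)$ consist of $X_0$ and of each other segment of $X$ independently with probability $1/g$. Let $T(g)$ be the set of trapezoids in the vertical decomposition of the nonempty faces of $\calA(R(g))$, and put $N(g)=\Ex|T(2g)|$. The \emph{conflict list} of a trapezoid $\tau$ consists of the $n_\tau$ segments of $X$ that meet its interior. The next lemma is a form of the exponential decay lemma of~\cite{AMS}.

\begin{lemma}\label{lem:sample}
For constants $a,b\ge0$ and any nonnegative weight function $w$ on trapezoids,
\[
\Ex\sum_{\tau\in T(g)}w(\tau)(n_\tau+1)^a\log^bn_\tau=O(g^a\log^bg)\cdot\Ex\sum_{\tau\in T(2g)}w(\tau).
\]
\end{lemma}
\begin{proof}
A trapezoid $\tau$ belongs to $T(g)$ exactly when its at most four defining segments are in $R(g)$, no conflicting segment is, and $\tau$ lies in a nonempty face. Given the first two conditions, deleting other segments preserves the third. Hence
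\[
\Pr[\tau\in T(g)]\le 2^4\Big(\frac{1-1/g}{1-1/(2g)}\Big)^{n_\tau}\Pr[\tau\in T(2g)]\le16e^{-n_\tau/(2g)}\Pr[\tau\in T(2g)].
\]
The lemma follows because $(x+1)^a\,e^{-x/(2g)}\log^bx=O(g^a\log^bg)$ for all $x\ge0$.
\end{proof}

In particular, $\Ex|T(g)|=O(N(g))$ and $\Ex\sum_\tau n_\tau=O(gN(g))$.

\begin{lemma}\label{lem:refine}
Suppose we are given $T(g)$, its conflict lists, and a convex cell $\Delta_\tau\subseteq\tau$ for each $\tau\in T(g)$, whose portals are its sides on the vertical walls of $\tau$. The regions containing points of $P$ can be reported in expected time
$O((N(g)+m)(g\log^4g+\log n)+\Ex\sum_\tau|\Delta_\tau|)$.
If $\Delta_\tau=\tau$ for all $\tau$, these regions are the nonempty faces of $\calA(X)$.
\end{lemma}
\begin{proof}
Locate the points in $T(g)$, and let $m_\tau$ be the number in $\tau$. Clip each conflicting segment to $\Delta_\tau$ by binary search; the cost is bounded using (\ref{eq:young}). Solve $\Delta_\tau$ by (F2) in $O((m_\tau+1)(n_\tau+1)\log^4n_\tau)$ time, and apply Lemma~\ref{lem:glue}. The bound follows from Lemma~\ref{lem:sample} with $w(\tau)=m_\tau+1$.
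\end{proof}

\section{The complexity of many faces}\label{sec:comb}

\subsection{The tight bound}

Przytycki~\cite[Theorem~1.2]{Pr} proved the following. On a connected oriented punctured surface of Euler characteristic $\chi<0$, a set of essential simple arcs between punctures has at most $2|\chi|(|\chi|+1)$ members if the arcs are pairwise non-homotopic and any two intersect at most once. An arc between two different punctures is always essential.

\begin{lemma}\label{lem:inc}
Any $m$ faces of $\calA(S)$ have at most $6n+8m^2$ incidences with the segments. Consequently, their size is $O((n+m^2)\alpha(n))$.
\end{lemma}
\begin{proof}
The second claim follows from the first by (F1). By symmetry, it is enough to bound by $3n+4m^2$ the number of pairs $(s,F)$ such that $F$ touches $s$ from above. We may assume $m\ge4$.

For each such pair choose one \emph{contact}, a point inside an edge on $s$ that has $F$ above it. In each face $F$ choose a center $o_F$, and join it within $F$ to all contacts of $F$ by simple curves that share only $o_F$. We call these curves \emph{spokes}. Two consecutive contacts on $s$, with $F$ on the left and $G$ on the right, define an arc from $o_F$ to $o_G$: it follows a spoke, then $s$, then a spoke. The arc is \emph{inner} if $s$ has further contacts on both sides of it. A segment with $k$ contacts has at least $k-3$ inner arcs, so it suffices to show that there are at most $4m^2$ inner arcs.

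Puncture the sphere at the centers and at infinity, so that $\chi=1-m$. Arcs of different segments intersect only where the segments cross. Arcs of one segment share at most a spoke and can be pulled apart. Thus the arcs fall into at most $2m(m-1)$ homotopy classes. Each class has two directions, so it remains to show that two inner arcs $\gamma\ne\gamma'$, both directed from $o_F$ to $o_G$, are not homotopic.

Suppose they are. They lie on different segments $s$ and $s'$. Let $\Gamma$ be $\gamma$ followed by the reverse of $\gamma'$, and let $w$ be the winding number of $\Gamma$. Then $w=0$ at every center other than $o_F$ and $o_G$.

From the left contact of $\gamma$, go left along $s$ to the next contact and follow its spoke. From the right contact, do the same going right. These two \emph{tails} end at centers where $w=0$, and both leave $\gamma$ on its right-hand side. Define two tails of $\gamma'$ likewise. A tail can meet $\Gamma$ again only at the crossing of $s$ and $s'$. So at most one of the four tails does, and none does if $\gamma$ and $\gamma'$ cross. For each tail that does not, $w=0$ just to the right of its arc at the point where the tail starts.

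If $\gamma$ and $\gamma'$ cross, then $w=0$ on the right of $\gamma$ both before and after their only crossing. This is impossible, since $w$ changes by one across $\gamma'$. Otherwise $\Gamma$ is a Jordan curve, and $w=0$ both on the right of $\gamma$ and on the right of $\gamma'$. These are opposite sides of $\Gamma$, which is again impossible.
\end{proof}

The tight bound now follows from two rounds of the usual division into long and short segments (see~\cite{AEGS}). We need two known results. First, $m$ faces in an arrangement of $n$ lines have size $O(m^{2/3}n^{2/3}+n)$~\cite{CEGSW}. Second, by the combination lemma~\cite{EGS}, if the faces containing $m$ points have sizes $\beta$ and $\rho$ in two arrangements of segments, then they have size $O(\beta+\rho+m)$ in the overlay.

\begin{theorem}\label{thm:comb}
Any $m$ faces in an arrangement of $n$ segments have $O(m^{2/3}n^{2/3}+n\alpha(n))$ edges.
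\end{theorem}
\begin{proof}
Let $\Phi(m,n)$ be the maximum size of at most $m$ faces among at most $n$ segments. We may assume $m\le n^2$, so that $m\le m^{2/3}n^{2/3}$. Put $x=m^{2/3}/n^{1/3}$. If $x>\log n$, the bound of~\cite{AEGS} suffices. Otherwise let $r=\lceil x\rceil+\alpha(n)=O(\log n)$.

Put one point in each face and take a $(1/r)$-cutting of the supporting lines. With $O(r^2)$ extra vertical cuts, each cell contains at most $m/r^2+1$ points and at most $n/r^2+1$ endpoints. Every edge of our faces appears in the solution of some cell.

In a cell, call a segment short if it has an endpoint there, and long otherwise. For the long segments alone, the solution has size $O((m/r^2+1)^{2/3}(n/r)^{2/3}+n/r)$, by the bound for lines and the zone theorem. The combination lemma then gives
\[
\Phi(m,n)=O(r^2)\,\Phi(m/r^2+2,\;n/r^2+1)+O(m^{2/3}n^{2/3}+nr+m).
\]
Apply this inequality twice with the same $r$, and then apply Lemma~\ref{lem:inc}:
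\[
\Phi(m,n)=O\big((n+m^2/r^4+r^4)\alpha(n)+m^{2/3}n^{2/3}+nr\big).
\]
Since $m^2=nx^3\le nr^3$, $r^4=O(n)$, and $nr=O(m^{2/3}n^{2/3}+n\alpha(n))$, the theorem follows.
\end{proof}

\subsection{The faces of a random sample}

For the rest of the paper, let
\[
d=\lceil\log^{1/10}n\rceil,\qquad \lambda=2^d .
\]
Thus $d\ge\alpha(n)\log^*n$, $\lambda=n^{o(1)}$, and $\lambda$ grows faster than any fixed power of $\log n$.

We need the following result of Hart and Sharir~\cite{HS}; see also~\cite{Ni}. If a sequence on $k$ symbols contains no subsequence $ababa$ and is a concatenation of $c$ blocks, each made of distinct symbols, then its length is $O(k+c\log^*c)$.

\begin{lemma}\label{lem:pocket}
Let $R$ be a set of at most $n$ segments. Among the edges of any $m$ faces of $\calA(R)$, only $O(|R|+m^2d)$ lie on segments that are crossed by more than $d$ segments of $R$.
\end{lemma}
\begin{proof}
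By symmetry we count only \emph{floor edges}, which have the face above them. Let $I$ be the number of incidences of the $m$ faces. By Lemma~\ref{lem:inc}, $I=O(|R|+m^2)$.

\emph{Chunks and runs.}
Traverse each boundary cycle from an arbitrary vertex, with its face on the left. By the consistency lemma of~\cite{GSS}, the floor edges on one segment appear in left-to-right order up to a cyclic shift. So they form at most two groups, one after the other, each ordered from left to right. Give each group its own symbol. The sequence of floor edges of a cycle then contains no $ababa$~\cite{GSS}. All the sequences together have $O(I)$ symbols and, by (F1), length $O(I\alpha(n))$.

Cut each sequence into \emph{chunks} of $d$ edges, the last possibly shorter. The sequences with more than one chunk have $O(I\alpha(n)/d)$ chunks in total. Keep one occurrence of each symbol in each chunk and apply the Hart--Sharir bound. Since $d\ge\alpha(n)\log^*n$, we obtain:
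\begin{itemize}
\item[(a)] The number of distinct symbols in a chunk, summed over all chunks, is $O(I)$.
\end{itemize}
A \emph{run} is a maximal $x$-monotone chain of floor edges. Slopes increase along a run, so its symbols are distinct. The direction of traversal passes through the vertical clockwise once at each segment endpoint, and counterclockwise at every other vertex where the $x$-direction reverses. The total turning is $\pm2\pi$, so a cycle through $e$ endpoints has at most $e+1$ runs. There are at most $I$ cycles. Hence:
\begin{itemize}
\item[(b)] The total number of runs is $O(|R|+I)$.
\end{itemize}

\emph{Pockets.}
Inside each face, draw a simple closed \emph{offset curve} very close to each boundary cycle. The part of the face beyond these curves is connected; call it the \emph{core}. Join the midpoint of each floor edge to the offset curve by a short vertical \emph{connector}.

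Let $a_1$ and $a_2$ be edges with the same symbol in one chunk, with $a_1$ first. Their connectors, the part of the offset curve from the first connector to the second, and the \emph{base}, that is, the subsegment between the two midpoints, form a Jordan curve. It avoids all cores, and it meets segments of $R$ only in the base. The \emph{pocket} $\Pi(a_1,a_2)$ is the open side of this curve that does not contain the core of the face. It lies to the right of the offset curve, and hence immediately above the base.
\begin{itemize}
\item[(c)] Let $\Pi$ and $\Pi'$ be pockets of different chunks, belonging to faces $F$ and $F'$. If $\Pi$ does not contain the core of $F'$ and $\Pi'$ does not contain the core of $F$, then $\Pi\cap\Pi'=\emptyset$.
\end{itemize}
To see this, note that the two boundaries can meet only in their bases. Bases on different segments cannot cross, since two Jordan curves cannot meet in exactly one transversal crossing. Suppose two bases on one segment overlap. Then an end of one of them, say that of $\Pi'$, is interior to the other. Its connector leads into $\Pi$ and reaches the core of $F'$, contrary to the assumption. So the boundaries are disjoint. The boundary of $\Pi'$ touches the core of $F'$ and therefore lies outside $\Pi$, and vice versa. This proves (c).

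Call a chunk \emph{bad} if one of its pockets contains one of the $m$ cores, or if its pockets together contain more than $d$ endpoints of $R$. By (c), pockets of different chunks of one face are disjoint. So each face has at most $m$ bad chunks of the first kind. Again by (c), there are at most $2|R|/d$ other bad chunks. Thus the bad chunks contain $O(m^2d+|R|)$ edges.

\emph{Good chunks.}
Suppose a chunk that is not bad contains edges $a_1,b_1,a_2,b_2$ in this order, with symbols $a\ne b$. These symbols belong to different segments. Following the connectors shows that $\Pi(a_1,a_2)$ contains the midpoint of $b_1$ but not that of $b_2$. So the segment of $b$ crosses the base between these two midpoints. It cannot cross the base twice, so its entire part to the left of the midpoint of $b_1$ lies in the pocket. We say that $b$ is \emph{left-trapped}. Symmetrically, the part of the segment of $a$ to the right of the midpoint of $a_2$ lies in $\Pi(b_1,b_2)$, and $a$ is \emph{right-trapped}.

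Suppose a symbol is both left-trapped and right-trapped in the chunk. Its segment $s$ is covered by a left part inside a pocket, a right part inside a pocket, and, if these do not cover $s$, the base of a pocket. A segment that crosses $s$ enters the corresponding pocket at the crossing and meets the boundary of that pocket at most once. So it has an endpoint in the pocket. Since the chunk is not bad, at most $d$ segments cross $s$.

The symbols whose segments have more than $d$ crossings can therefore be split into two sets, one with no left-trapped symbol and one with no right-trapped symbol. Each set induces a subsequence of the chunk with no $abab$. Such a sequence on $k$ symbols has fewer than $2k$ terms once equal neighbors are merged, and equal neighbors lie in different runs. By (a) and (b), the good chunks contribute $O(|R|+I)$ edges in total.
\end{proof}

A given segment is crossed by a few sampled segments, but not by none, for only a few sampling rates. This is the reason for the next lemma.

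\begin{lemma}\label{lem:avg}
Let $X=S$ and $X_0=\emptyset$. The average of $gN(g)$ over the $d$ values $g=2^j$, $d\le j<2d$, is $O(n+m^2\lambda^2d)$.
\end{lemma}
\begin{proof}
Let $R=R(2g)$. For $s\in S$, let $D_s$ be the number of segments of $R$ that cross $s$, and let $D'_s$ equal $D_s$ if $D_s\le d$ and $0$ otherwise. A segment of $R$ carries $D_s+1$ edges of $\calA(R)$. Lemma~\ref{lem:pocket} therefore gives
\[
|T(2g)|=O\Big(|R|+m^2d+\sum_{s\in R}D'_s\Big).
\]
Since $D'_s$ is independent of the event $s\in R$, and $g\le\lambda^2$, we get $gN(g)=O(n+m^2\lambda^2d+\sum_{s\in S}\Ex D'_s)$.

Fix $s$. The variable $D_s$ is binomial, and its mean $\mu_j$ halves when $j$ increases by one. We always have $\Ex D'_s\le\mu_j$. If $\mu_j\ge2d$, Chebyshev's inequality gives $\Ex D'_s\le4d/\mu_j$. Summing two geometric series, the sum of $\Ex D'_s$ over all $j$ is $O(d)$. Its average is therefore $O(1)$.
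\end{proof}

\section{Computing many faces}\label{sec:alg}

We first give an algorithm that takes $O(n\log n)$ expected time when $m$ is somewhat smaller than $\sqrt n$. The second algorithm extends this range to $m=O(\sqrt n\log^{3/2}n)$, where the two main terms of our bound are equal. A cutting then handles all $m$.

\subsection{The first algorithm}

Choose $g$ uniformly from the values in Lemma~\ref{lem:avg}, and draw $R=R(g)$ with $X=S$ and $X_0=\emptyset$. Compute the nonempty faces of $\calA(R)$ by (F2), and build $T(g)$ with a point location structure.

Next, shrink these faces infinitesimally and remove them from the box. What remains is a collection of polygonal domains. Every hole is bounded by the outer boundary of a different nonempty face, so there are at most $m$ holes in total. Preprocess the domains for point location and, by (F4), for ray shooting. Since $m^{2/3}|R|^{2/3}\le m^2+|R|$, Lemma~\ref{lem:inc} shows that all of this takes $O((|R|+m^2)\log^{O(1)}n)$ time. As $\Ex|R|\le n/\lambda$, the expectation is $O(n+m^2\lambda)$.

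To find the conflict lists, trace each segment of $S\setminus R$ from left to right. Inside a nonempty face we pass from one trapezoid to the next. Outside, one ray-shooting query finds where the segment next enters a nonempty face. The total time is $O((n+\sum_\tau n_\tau)\log n)$. Finally, apply Lemma~\ref{lem:refine} with $\Delta_\tau=\tau$.

We have $\log^4g=O(d^4)=O(\log n)$. By Lemmas~\ref{lem:sample} and~\ref{lem:refine}, the last two steps take $O((n+gN(g)+gm)\log n)$ expected time for fixed $g$. By Lemma~\ref{lem:avg}, this averages to $O((n+m^2\lambda^2d)\log n)$. We have proved the following.

\begin{theorem}\label{thm:first}
For $n$ segments and $m$ points, the nonempty faces can be computed in $O(n\log n+m^2\lambda^3)$ expected time, where $\lambda=2^{\lceil\log^{1/10}n\rceil}$.
\end{theorem}

\paragraph{Remark.}
With $m=1$, this is the $O(n\log n)$ bound for a single face. It does not depend on (F3).

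\subsection{The second algorithm}

Here $S$ has at most $n$ segments and $m=O(\sqrt n\log^{3/2}n)$. Put $\mu=\max\{m,\lceil\sqrt n\log^{3/2}n\rceil\}$ and $B=\lambda^4$. The output may now have $\Theta(n\log n)$ edges. We will describe every face by a convex polygon and a common set of only $O(n\alpha(n))$ further edges.

\paragraph{Slabs and classes.}
Draw $B-1$ vertical lines so that each of the $B$ slabs contains at most $\lceil m/B\rceil$ points. If a segment crosses at least two of these lines, its part between the first and the last is a \emph{long piece}. The at most two remaining parts are \emph{short pieces}, and each lies in one slab. The long pieces with the same first line and the same last line form a \emph{class}. For a class $C$, let $\sigma_C$ be the strip between those two lines. There are at most $B^2$ classes.

For each slab, compute the nonempty faces and the outer face of its short pieces. For each class, compute its outer face. By Theorem~\ref{thm:first}, the expected time is
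\[
O\big(n\log n+B(m/B+1)^2\lambda^3+B^2\lambda^3\big)=O(n\log n).
\]
Let $E$ be the set of edges of all these faces. It consists of $O(B^2)$ families, one per slab or class. By Lemma~\ref{lem:inc}, $|E|=O(n\alpha(n))$. The edges form $O(n)$ cycles, because each cycle is the outer boundary of a nonempty face or surrounds a connected component of pieces.

A class $C$ \emph{encloses} $p$ if $p$ is not in the outer face of $\calA(C)$. In that case $F_p(C)\subseteq\sigma_C$. Let $J_p$ be the intersection of the strips of the classes that enclose $p$, or the whole plane if there is none. For a strip $J$, let $L(J)$ be the set of supporting lines of the pieces in all classes $C$ with $\sigma_C\supseteq J$. Within $J$, these lines coincide with segments of $S$. Define the convex polygon $Q_p=F_p(L(J_p))$.

\begin{lemma}\label{lem:desc}
$F_p(S)$ is the component of $Q_p\setminus\bigcup E$ that contains $p$.
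\end{lemma}
\begin{proof}
The face $F_p(S)$ lies in $J_p$, so it avoids the lines of $L(J_p)$ and lies in $Q_p$. It also avoids $E$. Conversely, the component avoids the short pieces of each slab, because $E$ contains the boundary of their face containing $p$. For the same reason, it avoids each class that does not enclose $p$. It avoids each class that encloses $p$, because the lines of that class belong to $L(J_p)$. Hence it is contained in $F_p(S)$.
\end{proof}

\paragraph{Representing the convex polygons.}
The polygons $Q_p$ can overlap, so we do not construct them explicitly. The next lemma represents each of them as an intersection of shared polygons. It adapts the dual scheme of~\cite{W22} to our setting, in which different points use different sets of lines.

\begin{lemma}\label{lem:lists}
Suppose we are given between $\mu$ and $2\mu$ points $p$, with their strips $J_p$. In $O(n\log n)$ time we can compute a collection of convex polygons of total size $O(n\log n)$, and for each $p$ a list $A_p$ of these polygons, with the following properties. Each polygon in $A_p$ is the face containing $p$ in the arrangement of a subset of $L(J_p)$. The intersection of the polygons in $A_p$ is $Q_p$. Finally, $\sum_p|A_p|=O(\mu\sqrt n/\lambda^{10})$.
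\end{lemma}
\begin{proof}
Put $h=\lambda^{36}$ and $r=\lceil\sqrt{n/h}\,\rceil$. Build a hierarchical $(1/r)$-cutting of the lines $p^*$ dual to the points. Locate in it the points dual to the supporting lines of the long pieces. Split the dual points of each last-level cell into \emph{groups} of size at most $h$. There are $O(r^2)=O(n/h)$ groups.

For a given $p$, every dual point lies in exactly one of the following: a cell not crossed by $p^*$ whose parent is crossed, or a group whose cell is crossed by $p^*$. Summed over all $p$, the number of these cells and groups is $O(\mu r)$. Each will contribute $O(B^2)$ polygons to $A_p$, which gives $\sum_p|A_p|=O(\mu rB^2)=O(\mu\sqrt n/\lambda^{10})$.

\emph{Cells.} For each cell and each class represented in it, take the lines of the class whose dual points lie in the cell. Compute the polygon above all of them and the polygon below all of them. After presorting by class and slope, this takes $O(n)$ time per level, and $O(n\log n)$ in total. If $p^*$ does not cross the cell, then $p$ lies in one of the two polygons. For each cell listed for $p$, we add that polygon to $A_p$ for every class $C$ with $\sigma_C\supseteq J_p$.

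\emph{Groups.} A group is listed for $m'=O(\mu/r)=O(\sqrt h\log^{3/2}n)$ points. Order its pieces once by increasing left end and once by decreasing right end. Those contributing to $L(J_p)$ form the intersection of a prefix of the first order with a prefix of the second. Each prefix is a union of aligned blocks whose lengths are distinct powers of two.

A \emph{canonical set of type $(u,v)$} is the intersection of an aligned block of length $2^u$ in the first order with one of length $2^v$ in the second, where $0\le u,v\le\log h$. The sets of one type partition the group and have size at most $2^{\min\{u,v\}}$. Each point uses at most one set of each type. Apply (F3) to each canonical set and the points that use it, and add to $A_p$ the face containing $p$. A sweep over the convex faces identifies that face in $O(\log^2h)$ time per point.

Suppose the sets of type $(u,v)$ have $n_i$ lines and $m_i$ points. By H\"older's inequality,
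\[
\sum_i m_i^{2/3}n_i^{2/3}\le\Big(\sum_im_i\Big)^{2/3}\Big(\sum_in_i^2\Big)^{1/3}\le m'^{2/3}\big(h\,2^{\min\{u,v\}}\big)^{1/3}.
\]
Since $\sum_{u,v}2^{\min\{u,v\}/3}=O(h^{1/3})$, the time for one group is $O(m'^{2/3}h^{2/3}+(m'+h)\log^4h)=O(h\log n)$. So all groups take $O(n\log n)$ time, which also bounds the size of their polygons.
\end{proof}

\paragraph{Containers.}
We next separate points with different polygons $Q_p$, using few subsegments of $S$.

\begin{lemma}\label{lem:cont}
In $O(n\log n)$ time we can compute all strips $J_p$ and a set $Y$ of subsegments of $S$, consisting of $O(B^2)$ families of size $O(m)$, such that any two points of $P$ in the same face of $\calA(Y)$ have the same $J_p$ and the same $Q_p$.
\end{lemma}
\begin{proof}
Consider a class $C$ and a point $p\in\sigma_C$. The class encloses $p$ exactly when the face of $p$ among its supporting lines meets neither side of $\sigma_C$. Order the pieces of $C$ upward along one side. Let $s$ be the first that passes above $p$, and $s'$ the last that passes below $p$. The face misses this side exactly when both exist and $s$ precedes $s'$. In that case the wedge of $s$ and $s'$ containing $p$ also misses the side.

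A balanced tree on this order, with the upper and lower envelopes stored at every node, is built in $O(|C|\log n)$ time and finds $s$ and $s'$ in $O(\log^2n)$ time. Treating both sides of every class, we obtain all $J_p$ in $O(n\log n+mB^2\log^2n)$ time. For each class $C$ we also obtain a subset $C'$ of at most $4m$ pieces that encloses the same points of $P$ as $C$. We put the edges of the outer face of $\calA(C')$ into $Y$. There are $O(m)$ of them by the zone theorem, and they are found by (F2).

Now apply Lemma~\ref{lem:lists} to $P$, padded with perturbed copies to $\mu$ points. For each strip $J$, process the points with $J_p=J$ one at a time. We maintain a convex subdivision of the plane with one representative point per cell; it starts as a single cell, represented by the first point. For a new point $p$, find the representative $p'$ of its cell, and test by binary search whether $p'$ lies in every polygon of $A_p$. If so, $Q_p=Q_{p'}$. If not, the test yields a line of $L(J)$ that separates $p$ from $p'$. We split the cell along this line and make $p$ the representative of its part.

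A line of $L(J)$ never separates two points with the same polygon. So every processed point stays in a cell whose representative has the same polygon. With dynamic point location in monotone subdivisions~\cite{PT}, the time over all strips is $O(m\log^2n+\sum_p|A_p|\log n)=O(n)$. We put the splitting chords, clipped to $J$, into $Y$ as one family.

Suppose $p$ and $p'$ lie in one face of $\calA(Y)$. For each class $C$, they are both in the outer face of $\calA(C')$ or both outside it. So the same classes enclose them, and $J_p=J_{p'}=J$. The face lies in the strip of each enclosing class, hence in $J$. It therefore lies in one cell of the subdivision for $J$, which gives $Q_p=Q_{p'}$.
\end{proof}

We call the nonempty faces of $\calA(Y)$ \emph{containers}. Since they are disjoint, we can afford to list the relevant part of each $Q_p$ inside its container.

\begin{lemma}\label{lem:QZ}
In $O(n\log n)$ time we can compute a convex polygon $Q_Z$ for each container $Z$, of total size $O(n\log n)$, with the following property. For every $p\in P\cap Z$, we have $Q_p\subseteq Q_Z$, and the component of $Z\cap Q_Z$ containing $p$ lies in $Q_p$.
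\end{lemma}
\begin{proof}
Compute the containers by (F2) and decompose them into trapezoids. This takes $n^{2/3+o(1)}$ time. Let $w_Z$ be the number of trapezoids in $Z$. By (F6), $W=\sum_Zw_Z=O(mB^2\alpha(n))=O(\mu\lambda^9)$.

For each $Z$, take $\lceil\mu w_Z/W\rceil$ infinitesimally perturbed copies of one point $p\in P\cap Z$. This gives between $\mu$ and $2\mu$ points in total. Apply Lemma~\ref{lem:lists} to them, and let $A_Z$ be the shortest list among the copies for $Z$. Then
\[
\sum_Zw_Z|A_Z|\le\frac W\mu\cdot O(\mu\sqrt n/\lambda^{10})=O(\mu\sqrt n/\lambda)=O(n/\log n).
\]
For each trapezoid $\tau$ of $Z$ and each $f\in A_Z$, report the edges of $f$ that meet the interior of $\tau$. By binary search, this takes $O(\log n)$ time plus $O(1)$ time per edge. For a fixed $f$, the interiors of the sets $\tau\cap f$ are disjoint and convex, even for different containers. By (F6), the number of reports for $f$ is linear in $|f|$ plus the number of trapezoids paired with $f$. So there are $O(n\log n)$ reports in total.

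Let $Q_Z$ be the intersection of the half-planes that contain $p$ and are bounded by the lines of the edges reported for $Z$. We bucket-sort all reports, first by the rank of their slope and then by container. Each $Q_Z$ is then computed in linear time.

Clearly $Q_p\subseteq Q_Z$. A path in $Z$ that starts in $Q_p$ and leaves some $f\in A_Z$ must meet an edge of $f$ inside $Z$. That edge was reported, so the path leaves $Q_Z$. Since all points of $P\cap Z$ have the same $Q_p$, the lemma follows.
\end{proof}

\paragraph{Merging.}
Let $X$ be the normalization of $E\cup Y$. For a point $p\in P$ in a container $Z$, the component of $Q_Z\setminus\bigcup X$ containing $p$ is $F_p(S)$. Indeed, $F_p(S)$ lies in $Q_p\subseteq Q_Z$ and avoids $X$. Conversely, the component lies in $Z$, so it lies in $Q_p$ by Lemma~\ref{lem:QZ}, and hence in $F_p(S)$ by Lemma~\ref{lem:desc}.

We compute these components by sampling. Let $X_0$ consist of the $O(mB^2)$ members of $X$ that contain a segment of $Y$, and put $g=\lambda^9$. By Theorem~\ref{thm:comb}, the nonempty faces of $\calA(X_0)$ have $n^{2/3+o(1)}$ edges, and these edges form a family. The nonempty faces of a sample are determined by this family and by the sampled parts of the $O(B^2)$ families of $E$. So (F6) gives
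\[
N(g)=O\big((|E|/g+n^{2/3+o(1)}+mB^2)\alpha(n)\big)=O(n\alpha^2(n)/g).
\]
Draw $R=R(g)$. We have $\Ex|R|=O(n/\lambda^8)$, so (F2) and a plane sweep produce $T(g)$ in $O(n)$ expected time.

Every segment of $X\setminus R$ is a union of edges of $E$. For each family of $E$, we apply (F5) to its cycles together with the edges of $T(g)$, each of the latter being a chain of its own. The conflict lists can be read off the resulting overlays. Every point of the plane lies on $O(1)$ edges of $E$, so the total number of intersecting pairs is $O(|E|+B^2|T(g)|+\sum_\tau n_\tau)$. Recall that $E$ has $O(n)$ cycles. By Lemma~\ref{lem:sample}, the expected time is
\[
O\big(gN(g)+|E|\log^*n+n\log n+B^2N(g)\log n\big)=O(n\log n).
\]

Since $X_0\subseteq R$, each $\tau\in T(g)$ lies in a single container $Z$. Let $\Delta_\tau=\tau\cap Q_Z$; it is found in $O(\log n+|\Delta_\tau|)$ time. Applying (F6) to the edges of each $Q_Z$ gives $\sum_\tau|\Delta_\tau|=O(|T(g)|+n\log n)$. The regions of these cells that contain points of $P$ are exactly the components we want. Lemma~\ref{lem:refine} reports them in expected time
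\[
O\big(n\alpha^2(n)d^4+m\lambda^{10}+n\log n\big)=O(n\log n).
\]
This completes the second algorithm.

\begin{theorem}\label{thm:second}
For at most $n$ segments and $O(\sqrt n\log^{3/2}n)$ points, the nonempty faces can be computed in $O(n\log n)$ expected time.
\end{theorem}

\subsection{The main algorithm}

If $m\ge n^2/4$, we construct the whole arrangement and locate the points in $O(m\log n)$ time. Otherwise we follow the cutting scheme of Agarwal~\cite{Ag}. Let $k$ be the largest integer in $[4,n]$ with
\[
k/\log k\le(n^2/m)^{2/3},
\]
and put $r=n/k$. Compute a $(1/r)$-cutting of the supporting lines and locate the points in it. With $O(r^2)$ extra vertical cuts, each cell contains at most $m/r^2+1$ points. This takes $O(nr+m\log n)$ time.

Each cell meets $O(k)$ segments, and $m/r^2=mk^2/n^2\le\sqrt k\log^{3/2}k$. So Theorem~\ref{thm:second} solves each cell in $O(k\log k)$ expected time. We then apply Lemma~\ref{lem:glue}, with all sides as portals. The total expected time is
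\[
O(r^2k\log k+r^2\log r+m\log n).
\]
If $k=n$, this is $O((m+n)\log n)$. Otherwise $k/\log k=\Theta((n^2/m)^{2/3})$ by the maximality of $k$. Then $r^2k\log k=n^2(\log k)/k=O(m^{2/3}n^{2/3})$ and $r^2=O(m)$. We obtain our main result.

\begin{theorem}\label{thm:main}
For $n$ segments and $m$ points in the plane, the faces of the arrangement that contain the points can be computed in $O(m^{2/3}n^{2/3}+(m+n)\log n)$ expected time.
\end{theorem}

To make the bound sensitive to $K$, we use the cuttings of de Berg and Schwarzkopf~\cite{BS}, as was done in~\cite{W22}. For $1\le r\le n$, they divide the plane into $O(r+Kr^2/n^2)$ cells of constant size, each meeting $O(n/r)$ segments, in $O(n\log r+Kr/n)$ expected time. We estimate $K$ by sampling, which avoids the cost of repeated guessing.

Test $n-1$ independent uniformly random pairs of segments, and let $\kappa$ be one plus the number of pairs that cross. Each pair crosses with probability $\pi=K/\binom n2$. Hence $\Ex\kappa=1+2K/n$. If $K>0$, then also $\Ex[1/\kappa]=(1-(1-\pi)^n)/(n\pi)\le n/(2K)$. So $\Ex[K/\kappa]\le n$ in all cases.

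Take $r=n/\kappa$. The cutting has $q=O(n/\kappa+K/\kappa^2)$ cells, each meeting $O(\kappa)$ segments. Solve the cells by Theorem~\ref{thm:main} and assemble the faces by Lemma~\ref{lem:glue}. By H\"older's inequality, the expected time for a given $\kappa$ is
\[
O\big(m^{2/3}(q\kappa^2)^{1/3}+(q\kappa+m)\log n\big)=O\big(m^{2/3}(n\kappa+K)^{1/3}+(n+K/\kappa+m)\log n\big).
\]
Now take the expectation over $\kappa$, using the concavity of the cube root and $m^{2/3}n^{1/3}\le m+n$.

\begin{theorem}\label{thm:K}
For $n$ segments with $K$ crossings and $m$ points in the plane, the faces of the arrangement that contain the points can be computed in $O(m^{2/3}K^{1/3}+(m+n)\log n)$ expected time. The algorithm does not need to know $K$.
\end{theorem}

\paragraph{Remark.}
It remains open whether these bounds can be achieved deterministically, even for a single face.

\end{document}
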